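\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\fam}{\mathcal{P}}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\poly}{poly}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Fully Dynamic Reachability Trees in Almost-Linear Query Time\\ and Truly Subquadratic Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider fully dynamic directed graphs in which a query names a source and asks for all the vertices it reaches. In dense graphs, the only known way to answer such queries in $n^{1+o(1)}$ time has been to maintain the entire transitive closure, at quadratic cost per update.

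We show that this cost is unnecessary. We give a data structure with $n^{1+o(1)}$ query time and $O(n^{1.887})$ worst-case update time. With $O(n^{1.917})$ amortized update time, a query can also return a reachability tree in $n^{1+o(1)}$ worst-case time, in general digraphs and against an adaptive adversary. These query bounds are optimal up to the $n^{o(1)}$ factor. Another choice of parameters gives $O(n^{1.472})$ worst-case time for both updates and single-source queries. The worst-case trade-offs also hold, deterministically, for dynamic matrix inverse with row and column queries.

The main tool is a representation of an $n\times n^{\delta}\times n$ matrix product that is built in truly subquadratic time and from which any row is recovered in almost-linear time. It combines coded caching with Nisan--Wigderson designs and uses matrix multiplication only as a black box.
\end{abstract}

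\section{Introduction}

In the \emph{fully dynamic reachability} problem, a directed graph $G$ on $n$ vertices undergoes edge insertions and deletions, and a data structure answers questions about its transitive closure. A \emph{pair query} asks whether $s$ can reach $v$. A \emph{single-source query} asks for the set of all vertices that $s$ can reach, and a \emph{tree query} asks for an out-tree rooted at $s$ that spans this set. The source $s$ is part of the query. The last two kinds of queries are the dynamic counterparts of a graph search, and their answers may have size $\Omega(n)$.

The closure can be stored explicitly with $O(n^2)$ time per update~\cite{DI08,Rod08,San04}, and then a single-source query takes optimal $O(n)$ time. No explicit representation can be updated faster, since one edge may change $\Omega(n^2)$ entries. Demetrescu and Italiano~\cite{DI05} (for DAGs) and Sankowski~\cite{San04} (for general digraphs) obtained subquadratic updates by keeping the effect of the last $n^\delta$ updates as an unevaluated product of an $n\times n^\delta$ and an $n^\delta\times n$ matrix. For $\delta\le 1/2$, current matrix multiplication bounds make the update time $n^{2-\delta+o(1)}$, whereas a single-source query takes $O(n^{1+\delta})$ time. So whatever is saved on updates is lost on queries. Van den Brand, Nanongkai and Saranurak~\cite{BNS19} formulated \emph{hinted matrix-vector conjectures} under which this loss is unavoidable.

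Alman and Vassilevska Williams~\cite{AV26} recently refuted these conjectures for small $\delta$. For $\delta<0.1204$ and every $q>0$, they preprocess such a \emph{thin product} in $O(n^{2-\gamma\delta})$ time, where $\gamma>0$ depends on $q$, and then return any entry in $O(n^{q\delta})$ time. A row therefore costs $O(n^{1+q\delta})$, which is still polynomially more than its size. Subsequent work~\cite{Sub26} gives $O(n^{1.4999})$ update time and $O(n^{0.4999})$ pair query time, and so $O(n^{1.4999})$ time for single-source queries.

Reporting trees is harder, particularly against an \emph{adaptive adversary}, who chooses each operation after seeing the earlier answers. Karczmarz, Mukherjee and Sankowski~\cite{KMS22} gave the first subquadratic bounds in this setting. Their tree queries take $O(n^{1.765})$ time in DAGs and $n^{11/6+o(1)}$ time in general digraphs. Shortest paths were later treated in~\cite{AB24,BK23}.

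As far as we know, no previous data structure combines truly subquadratic updates with $n^{1+o(1)}$-time single-source queries. This is so even for DAGs, for an oblivious adversary, and without trees.

\subsection{Our results}

\subsubsection{Single-source and tree queries}

We show that both bounds can be had at once.

\begin{theorem}\label{t:reach}
Let $G$ be a digraph subject to single-edge insertions and deletions. There are data structures that list the vertices reachable from a query vertex (or the vertices that can reach it), with the following \emph{worst-case} bounds:
\begin{enumerate}[(1)]
\item $O(n^{1.887})$ per update and $n^{1+o(1)}$ per query,
\item $\Ot(n^{1.995})$ per update and $\Ot(n)$ per query,
\item $O(n^{1.472})$ per update and per query.
\end{enumerate}
They are initialized in $n^{9/4+o(1)}$ time, are Monte Carlo randomized, and are correct with high probability against an adaptive adversary.
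\end{theorem}

Items (1) and (3) use the recent bounds on rectangular matrix multiplication~\cite{ABZ26,Ope26,Uzn26}. The update and query bounds in item (2) need only Coppersmith's algorithm from 1982~\cite{Cop82}.

The same query time is possible when the paths are requested as well.

\begin{theorem}\label{t:tree}
Let $G$ be a digraph subject to single-edge insertions and deletions. After polynomial-time preprocessing, one can support updates in $n^{23/12+o(1)}=O(n^{1.917})$ \emph{amortized} time and report a reachability tree from any query vertex in $n^{1+o(1)}$ \emph{worst-case} time. The data structure is Monte Carlo randomized and correct with high probability against an adaptive adversary.
\end{theorem}

A tree from $s$ contains a path to every reachable target. Hence Theorem~\ref{t:tree} gives almost-optimal worst-case query time for both reporting problems of~\cite{KMS22}. Its update time is larger than their $n^{11/6+o(1)}$, but remains truly subquadratic.

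\subsubsection{Thin products and dynamic matrix inverse}

Both theorems rest on a static result. Matrices are over $\Fp$, for a prime $n\le p\le\poly(n)$.

\begin{theorem}\label{t:thin}
Let $0\le\delta\le 0.1137$. An $n\times n^\delta$ matrix $X$ and an $n^\delta\times n$ matrix $Y$ can be preprocessed deterministically in $n^{1.8863+\delta+o(1)}$ time so that any row of $XY$ can be computed in $n^{1+o(1)}$ time.
\end{theorem}

For example, at $\delta=1/18$ the preprocessing and row exponents stated in~\cite{AV26} are $1.9965$ and about $1.024$. Ours are $1.942$ and $1$. Unlike~\cite{AV26}, we do not speed up queries for single entries, and we leave open whether $n^{o(1)}$-time pair queries are compatible with truly subquadratic updates.

\begin{theorem}\label{t:inverse}
Each pair of worst-case bounds in Theorem~\ref{t:reach} is achieved deterministically for:
\begin{enumerate}[(a)]
\item row and column queries to an $n\times n$ matrix subject to additions of rank-one matrices $xy^{\top}$,
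\item row and column queries to the inverse of an $n\times n$ matrix subject to single-entry changes that keep it nonsingular.
\end{enumerate}
\end{theorem}

Fast matrix multiplication is necessary for (a). Making $n^\delta$ updates and then $n$ queries evaluates a thin product, so update time $n^{2-\delta}$ with query time $n^{1+o(1)}$ yields an $n^{2+o(1)}$-time algorithm for that product.

\section{Preliminaries}\label{s:prelim}

We identify $V$ with $\{1,\dots,n\}$ and write $R(s)$ for the set of vertices reachable from $s$, including $s$. We abbreviate \emph{strongly connected component} to SCC. The model is the word RAM with $\Theta(\log n)$-bit words, and sequences of operations have polynomial length. A bound $n^{c+o(1)}$ means that $O(n^{c+\eta})$ can be achieved for every fixed $\eta>0$.

Let $\omega(x,y,z)$ be the exponent of multiplying an $n^x\times n^y$ matrix by an $n^y\times n^z$ matrix. This function is symmetric and convex~\cite{LR83}. The next theorem extends the bound $\omega\le 9/4$ of~\cite{Ope26}; see also~\cite{Uzn26}.

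\begin{theorem}[{\cite[Theorem 1.2]{ABZ26}}]\label{t:mm}
Over every field, for $x\ge y\ge z\ge0$, we have $\omega(x,y,z)=x+y$ if $z(x+y)\le xy$. Otherwise,
\[
\omega(x,y,z)\le\frac{(xy+yz+zx)^2}{4xyz}.
\]
\end{theorem}

A fixed bilinear algorithm over $\mathbb{Q}$ is valid modulo every large prime, so these bounds apply although $p$ grows with $n$.

\begin{theorem}[\cite{Cop82}; see also~\cite{Wil14}]\label{t:cop}
An $N\times N^{0.17}$ matrix and an $N^{0.17}\times N$ matrix can be multiplied in $\Ot(N^2)$ time.
\end{theorem}

We use Sankowski's reduction of reachability to matrix inversion~\cite{San04}. Choose an independent uniform $\xi_{uv}\in\Fp$ for each ordered pair of vertices. Put $A_{uv}=\xi_{uv}$ if $uv$ is an edge of $G$, and $A_{uv}=0$ otherwise. Let $B=(I-A)^{-1}$. We call a set $T\subseteq V$ a \emph{test}, and say that it is \emph{positive for $s$} if $T\cap R(s)\ne\emptyset$.

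\begin{lemma}\label{l:test}
Fix $G$, $s$ and $T$. With probability at least $1-2n/p$, the matrix $B$ exists, and $\sum_{v\in T}B_{sv}\neq0$ if and only if $T$ is positive for $s$.
\end{lemma}
\begin{proof}
Treat the $\xi_{uv}$ as variables. As a power series, $\sum_{v\in T}B_{sv}$ is the sum of the monomials of all walks from $s$ to $T$. It is zero if there is no such walk. Otherwise, the monomial of a simple path from $s$ to $T$ occurs exactly once. Both $\det(I-A)$, which has constant term $1$, and $\det(I-A)\sum_{v\in T}B_{sv}$ are polynomials of degree at most $n$. Apply the Schwartz--Zippel lemma to each.
\end{proof}

Our graph algorithms use the values $\xi_{uv}$ only to evaluate tests, which makes these values safe against an adaptive adversary. To see this, consider the ideal execution in which every test receives its true outcome. The graphs and tests arising in it are independent of the $\xi_{uv}$. For a large enough $p=\poly(n)$, the conclusion of Lemma~\ref{l:test} holds for all of them with high probability. In that case the real and ideal executions coincide.

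\section{Row queries in thin matrix products}\label{s:thin}

Let $X$ be an $n\times D$ matrix and $Y$ a $D\times n$ matrix. Cut every row of $XY$ into $K$ pieces. Instead of the pieces, we will store \emph{packets}, each of which is a sum of $S$ pieces from different rows. This takes $S$ times less space than $XY$. To recover a row, we read the $K$ packets containing its pieces and subtract the unwanted summands.

Decoding sums in this way is the idea of coded caching, due to Maddah-Ali and Niesen~\cite{MN14}; see also~\cite{AMS12,STD17}. There the receiver already knows the unwanted summands. We have to compute them, and they have about $Sn$ entries in total. We will arrange that all the unwanted summands of one query involve only a few column blocks of $Y$. Their $K$ sums then form a single thin matrix product with only $O(n)$ entries.

\subsection{Weak designs}

For two words of equal length, let $\agr(w,w')$ be the number of positions at which they agree. We need a symmetric form of the weak designs of Raz, Reingold and Vadhan~\cite{RRV02}, which relax the designs of Nisan and Wigderson~\cite{NW94}. The proof is essentially theirs.

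\begin{lemma}\label{l:design}
Let $k\ge2$ be a constant and $a=O(\log n)$. In $\Ot(S^2)$ time one can deterministically find words $w_1,\dots,w_S\in\{1,\dots,k\}^a$ such that for every $\sigma$,
\[
\sum_{\tau\ne\sigma}2^{\agr(w_\sigma,w_\tau)}\le 4S\,(1+1/k)^a .
\]
\end{lemma}
\begin{proof}
For two independent uniform words, the expectation of $2^{\agr}$ is $\mu=(1+1/k)^a$. So for $2S$ such words, the sum of $2^{\agr}$ over ordered pairs of distinct indices has expectation at most $4S^2\mu$. Fix the letters one at a time without increasing the conditional expectation. For each pair, this expectation is a product of $a$ explicit factors, and each letter affects $O(S)$ pairs. In the end, at most $S$ words contribute more than $4S\mu$ each. Keep $S$ of the others.
\end{proof}

\subsection{Packets}

Let $K=2^a$, and assume that $S=O(K)$ and $SK^{k-1}=O(n)$. Consider the $K^k$ binary arrays $u$ with $a$ rows and $k$ columns. The word $w_\sigma$ selects one cell in each row of $u$, namely the cell $(h,w_\sigma(h))$ in row $h$. Let $c_\sigma(u)\in\{0,1\}^a$ list the selected bits, and let $r_\sigma(u)\in\{0,1\}^{a(k-1)}$ list the remaining ones. For every $\sigma$, the map $u\mapsto(c_\sigma(u),r_\sigma(u))$ is a bijection.

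Pad $Y$ with zero columns and cut it into $K$ blocks $Y_c$, $c\in\{0,1\}^a$, each of size $D\times\lceil n/K\rceil$. Put $g=\lceil n/(SK^{k-1})\rceil$ and pad $X$ to $gSK^{k-1}=O(n)$ rows. Name these rows $X_{\gamma,\sigma,r}$, where $1\le\gamma\le g$, $1\le\sigma\le S$ and $r\in\{0,1\}^{a(k-1)}$. For every $\gamma$ and $u$, we store the packet
\begin{equation}\label{e:packet}
\Pi(\gamma,u)=\sum_{\tau=1}^{S}X_{\gamma,\tau,r_\tau(u)}\,Y_{c_\tau(u)} .
\end{equation}
There are $gK^k=O(nK/S)$ packets, each a vector of length $\lceil n/K\rceil$.

All the packets are computed by one matrix product. The right factor is the $KD\times\lceil n/K\rceil$ matrix obtained by stacking the blocks $Y_c$. The left factor has a row for each $(\gamma,u)$ and a group of $D$ columns for each $c$. We start with zeros and, for every $\tau$, add $X_{\gamma,\tau,r_\tau(u)}$ to the group $c_\tau(u)$ of row $(\gamma,u)$. Since $S=O(K)$, building this factor takes time nearly linear in its size.

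Now suppose that row $(\gamma,\sigma,r)$ of $XY$ is requested. For $c\in\{0,1\}^a$, let $u_c$ be the array with $c_\sigma(u_c)=c$ and $r_\sigma(u_c)=r$. By~\eqref{e:packet}, piece $c$ of the answer is
\begin{equation}\label{e:decode}
X_{\gamma,\sigma,r}\,Y_c=\Pi(\gamma,u_c)-\sum_{\tau\ne\sigma}X_{\gamma,\tau,r_\tau(u_c)}\,Y_{c_\tau(u_c)} .
\end{equation}
The following count is the one used in the reconstruction argument of~\cite{NW94,RRV02}.

\begin{lemma}\label{l:few}
The set $\mathcal{Z}=\{c_\tau(u_c):\tau\neq\sigma,\ c\in\{0,1\}^a\}$ has size at most $Z:=4S(1+1/k)^a$.
\end{lemma}
\begin{proof}
If $w_\tau(h)\ne w_\sigma(h)$, then bit $h$ of $c_\tau(u_c)$ is a bit of $r$ and does not depend on $c$. Hence $c_\tau(u_c)$ takes at most $2^{\agr(w_\sigma,w_\tau)}$ values as $c$ varies. Sum over $\tau$ and apply Lemma~\ref{l:design}.
\end{proof}

We compute the $K$ sums in~\eqref{e:decode} in the same way as the packets, except that we stack only the blocks indexed by $\mathcal{Z}$. The left factor now has one row for each $c$, and at most $ZD$ columns. Finding $\mathcal{Z}$ and building this factor takes $\Ot(KZD)$ time, since $S\le Z$. A query is thus one $K\times ZD\times\lceil n/K\rceil$ product followed by $O(n)$ subtractions.

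Put $\lambda_k=\log_2(1+1/k)$, so that $Z=4SK^{\lambda_k}$. Taking $a=\lfloor f\log_2n\rfloor$ and $S=\lceil n^{\beta}\rceil$ gives the following.

\begin{lemma}\label{l:rows}
Let $k\ge2$ be an integer, $0\le\beta\le f$, $\beta+(k-1)f\le1$, and $D\le n^\delta$. Up to polylogarithmic factors, the matrices $X,Y$ can be preprocessed at the cost of one
\[
n^{1+f-\beta}\times n^{f+\delta}\times n^{1-f}
\]
matrix product, so that any row of $XY$ can be computed at the cost of one
\[
n^{f}\times n^{\delta+\beta+\lambda_kf}\times n^{1-f}
\]
matrix product. Both algorithms are deterministic.
\end{lemma}

\subsection{Choosing the parameters}

Call a triple $(\delta_0,U,Q)$ \emph{admissible} if the following two conditions hold.
\begin{itemize}
\item For every $D\le n^{\delta_0}$, an $n\times D\times n$ product can be preprocessed in $O(DU)$ time for row queries taking $O(Q)$ time.
\item An $n\times n^{\delta_0}\times n$ product can be computed explicitly in $O(n^{\delta_0}U)$ time.
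\end{itemize}

\begin{lemma}\label{l:params}
The following triples are admissible:
\begin{enumerate}[(1)]
\item $(0.1137,\ n^{1.8863+o(1)},\ n^{1+o(1)})$,
\item $(0.005,\ \Ot(n^{1.995}),\ \Ot(n))$,
\item $(0.53,\ n^{1.4717+o(1)},\ n^{1.471+o(1)})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $D=n^\delta$ and apply Lemma~\ref{l:rows}. In (1) and (3), we may round $\delta$ up to a fine constant-size grid in $[0,\delta_0]$, so the $o(1)$ terms are uniform in $D$.

(1) Take $k=5$, $f=0.22$ and $\beta=0.1137-\delta$. Then $\beta+4f<1$. Since $\lambda_5<0.2631$, the inner exponent of the query product is
\[
\delta+\beta+\lambda_5f<0.1716=0.22\cdot0.78 .
\]
By Theorem~\ref{t:mm}, a query takes $n^{1+o(1)}$ time. The preprocessing product has outer exponents $x=1.22-\beta>1.1$ and $y=0.78$, and inner exponent at most $0.3337<0.45<xy/(x+y)$. Its cost therefore has exponent $x+y=1.8863+\delta$. Finally, $\omega(1,0.1137,1)=2$.

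(2) Take $k=17$, $f=0.06$ and $\beta=0.005-\delta$. Then $\beta+16f<1$. Since $\lambda_{17}<0.0825$, the inner exponent of the query product is below $0.01<0.17f$. That of the preprocessing product is at most $0.065<0.17(1-f)$. Cut each output matrix into squares and apply Theorem~\ref{t:cop}. The costs are $\Ot(n)$ and $\Ot(n^{2-\beta})$, respectively. The explicit product takes $\Ot(n^2)$ time.

(3) For $\delta\le0.47$, just store $X$ and $Y$ and answer a query in $O(nD)$ time. Otherwise take $k=9$, so $\lambda_9<0.1521$. The two choices below satisfy the conditions of Lemma~\ref{l:rows}, and the last two columns follow from Theorem~\ref{t:mm}.
\[
\begin{array}{ccc|cc}
\delta&f&\beta&\omega(1+f-\beta,\,f+\delta,\,1-f)-\delta&\omega(f,\,\delta+\beta+\lambda_9f,\,1-f)\\\hline
0.47&0.090&0.076&<1.466&<1.470\\
0.53&0.118&0.041&<1.471&<1.471
\end{array}
\]
For intermediate $\delta$, interpolate $f$ and $\beta$ linearly and use the convexity of $\omega$. Finally, $\omega(1,0.53,1)-0.53\le 1+1/2.12<1.4717$.
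\end{proof}

Item (1) of Lemma~\ref{l:params} proves Theorem~\ref{t:thin}.

\section{Overview of the dynamic data structures}

An edge update changes the matrix $B$ by a rank-one term. In Section~\ref{s:dynamic} we group the recent terms into $O(\log n)$ thin products and preprocess each as above. This gives Theorems~\ref{t:reach} and~\ref{t:inverse}.

To obtain a tree, it suffices to have sparse certificates for the SCCs and, for each reached SCC other than that of the source, one edge entering it from a reached vertex. Such edges can be decoded from $\Ot(n)$ random tests, all of which are evaluated by one single-source query. Installing new tests costs a full matrix product, so they must stay fixed for a long phase. This causes two difficulties, which we resolve in Section~\ref{s:tree}.

First, the tests depend on the SCCs, and one deletion may create $\Omega(n)$ new SCCs. We show that a directed expander hierarchy predicts all but a few of the SCCs present at any moment of a phase. Second, the reported trees reveal the random tests to the adversary. We show that even an adversary who knows all the tests can spoil only a few of them for any one query, and we repair those failures by slower methods.

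\section{Fully dynamic single-source queries}\label{s:dynamic}

We use the logarithmic method with background rebuilding~\cite{BS80,OvL81}.

\begin{lemma}\label{l:rankone}
Let $(\delta_0,U,Q)$ be admissible. An $n\times n$ matrix can be maintained under rank-one additions in $\Ot(U)$ worst-case time, with row and column queries in $\Ot(Q)$ worst-case time.
\end{lemma}
\begin{proof}
Let $2^J$ be the largest power of two not exceeding $n^{\delta_0}$. For $0\le j\le J$, a \emph{level-$j$ batch} consists of the updates numbered $i2^j+1,\dots,(i+1)2^j$ for some $i\ge0$. Their sum is an $n\times2^j\times n$ product. When a batch is complete, we start a job. For $j<J$, the job preprocesses the product for row queries. For $j=J$, it evaluates the product, adds it to the most recent explicit version of the matrix, and writes the result to a new array. The job takes $O(2^jU)$ time, and we spread it evenly over the next $2^j$ updates. Each update thus costs $O(U)$ per level.

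After $m$ updates, put $m_j=\max\{0,(\lfloor m/2^j\rfloor-1)2^j\}$. The jobs of all level-$j$ batches ending at or before $m_j$ have finished. In particular, we have the explicit matrix as of update $m_J$. For $j<J$, the updates $m_{j+1}+1,\dots,m_j$ form at most two level-$j$ batches, and at most one update comes after $m_0$. A row of the current matrix is therefore a sum of $O(\log n)$ rows, each available in $O(Q)$ time. Older batches are discarded. For columns, run a second copy on the transpose.
\end{proof}

Suppose that $B=M^{-1}$ and that $\theta$ is added to the entry $M_{uv}$. By the Sherman--Morrison formula, the new inverse is
\begin{equation}\label{e:sm}
B+x\,(e_v^{\top}B),\qquad\text{where } x=-\frac{\theta}{1+\theta B_{vu}}\,Be_u .
\end{equation}
So the update takes one column query, one row query and one rank-one addition. Together with Lemmas~\ref{l:params} and~\ref{l:rankone}, this proves Theorem~\ref{t:inverse}.

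Now let $M=I-A$ as in Section~\ref{s:prelim}. An edge update changes one entry of $M$. By Lemma~\ref{l:test} for one-vertex tests, the support of row $s$ of $B$ is $R(s)$, and the support of column $s$ is the set of vertices that can reach $s$. The initialization is dominated by one matrix inversion. This proves Theorem~\ref{t:reach}.

\begin{remark}
For insertions only, the update and query bounds of Theorem~\ref{t:reach} hold deterministically. Maintain a nonnegative integer matrix whose support is the transitive closure, starting from the $0/1$ matrix. When $uv$ is inserted, add the outer product of the indicator vectors of the supports of column $u$ and row $v$. The entries never exceed $n^2$, so Lemma~\ref{l:rankone} applies with $p>n^2$.
\end{remark}

\section{Fully dynamic reachability trees in general digraphs}\label{s:tree}

In this section we prove Theorem~\ref{t:tree}. We use the following results of~\cite{KMS22}. All hold with high probability against an adaptive adversary, and the last one builds on~\cite{BPW19}.

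\begin{theorem}[{\cite[Sections 5--7]{KMS22}}]\label{t:kms}
\leavevmode
\begin{enumerate}[(a)]
\item In a fully dynamic digraph, tree queries can be supported with $n^{11/6+o(1)}$ amortized update time and $n^{11/6+o(1)}$ worst-case query time.
\item The SCCs of a fully dynamic digraph can be maintained explicitly in $O(n^{1.529})$ amortized time per update.
\item Under edge deletions, one can maintain in $\Ot(n^2)$ total time the SCCs, a topological order of them, and a table giving, for each ordered pair of SCCs, an edge from the first to the second if there is one.
\end{enumerate}
\end{theorem}

As in~\cite{KMS22}, we work in phases. Each consists of $t=\lceil n^{11/24}\rceil$ updates. Let $G_0$ be the graph at the start of the phase, let $G^-$ be $G_0$ without the edges deleted during the phase, and let $E^+=E(G)\setminus E(G^-)$. Then $|E^+|\le t$. We can afford $n^{23/12+o(1)}$ time per update, and hence $n^{19/8+o(1)}$ time at the start of each phase.

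We regard $G^-$ as a fully dynamic graph that receives the edges $E^+$ when the phase ends. On both $G$ and $G^-$ we run the data structures of Theorem~\ref{t:reach}(1) and Theorem~\ref{t:kms}(a),(b). On $G^-$ we also run that of Theorem~\ref{t:kms}(c), restarting it in each phase. All of this, and everything in Sections~\ref{s:skeleton}--\ref{s:enter}, is done for the reversed graph too.

\subsection{Skeletons and paths}\label{s:skeleton}

A \emph{skeleton} of a digraph is a subgraph with $O(n)$ edges and the same SCCs.

\begin{lemma}\label{l:skeleton}
Skeletons of $G$ and $G^-$ can be recomputed after each update in $n^{23/12+o(1)}$ time.
\end{lemma}
\begin{proof}
For each SCC $C$, we take an out-tree and an in-tree that span $C$ and have a common root. If $|C|\le n^{11/12}$, we find them by graph search in $O(|C|^2)$ time. These costs sum to $O(n^{23/12})$. For each of the at most $n^{1/12}$ other SCCs, we make two queries to Theorem~\ref{t:kms}(a), one in the reversed graph, and restrict the trees to $C$. The restrictions are trees because a path between two vertices of $C$ stays in $C$. The queries cost $n^{1/12+11/6+o(1)}$ in total.
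\end{proof}

The next lemma adapts the path search of~\cite{KMS22}.

\begin{lemma}\label{l:paths}
Given $s\in V$ and $L\subseteq V$, in $(t+|L|)\,n^{1+o(1)}$ time one can find a subgraph of $G$ in which $s$ reaches every vertex of $L\cap R(s)$.
\end{lemma}
\begin{proof}
We first show how to find a path from $u$ to $v$ in $G^-$, if there is one, in $n^{1+o(1)}$ time. With one query, mark the SCCs of $G^-$ that can reach $v$. Start at the SCC of $u$ and scan the later SCCs once, in topological order. Move to the scanned SCC whenever it is marked and is entered by an edge from the current one. Every marked SCC other than that of $v$ has an edge to a later marked SCC, so we end at the SCC of $v$. The edges used, together with the skeleton of $G^-$, contain the required path.

Call $s$ and the heads of the edges of $E^+$ \emph{ports}. Query the set reachable from each port in $G^-$. Link a port $u$ to a port $v$ if $u$ can reach, in $G^-$, the tail of an edge of $E^+$ with head $v$. Search this auxiliary graph from $s$ in $O(t^2)$ time. A vertex lies in $R(s)$ exactly if some discovered port can reach it in $G^-$. For each link of the search tree, output a path in $G^-$ and an edge of $E^+$ that realize it. For each vertex of $L\cap R(s)$, output a path to it in $G^-$ from a discovered port.
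\end{proof}

\subsection{Predicting the strongly connected components}

We need the directed expander hierarchy of Bernstein, Blikstad, Saranurak and Tu. Such hierarchies have been applied to connectivity under failures before; see~\cite{PT07} for undirected graphs and~\cite{HSW25} for directed graphs.

\begin{theorem}[\cite{BBST24}]\label{t:hier}
In $n^{2+o(1)}$ time one can, with high probability, partition the edges of a digraph into sets $E_0,\dots,E_h$, where $h=O(\log n)$, so that the following holds for $H_i=(V,E_0\cup\dots\cup E_i)$ and some $\phi=n^{-o(1)}\le1$. The graph $H_0$ is acyclic. For every $i\ge1$, every SCC $W$ of $H_i$ and every partition $W=W'\cup W''$, the graph $H_i$ has at least $\phi\min\{\vol(W'),\vol(W'')\}$ edges from $W''$ to $W'$. Here $\vol$ counts the endpoints of those edges of $E_i$ that lie within $W$.
\end{theorem}

At the start of a phase we compute this hierarchy for $G_0$. Let $\fam$ be the family of all SCCs of $H_0,\dots,H_h$. It is a union of $O(\log n)$ partitions of $V$. Call an SCC $C$ of the current graph $G$ \emph{regular} if $C\in\fam$ and no edge with its head in $C$ has been inserted or deleted in this phase. Otherwise, call it \emph{exceptional}.

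\begin{lemma}\label{l:exceptional}
At all times, $G$ has at most $t\,n^{o(1)}$ exceptional SCCs.
\end{lemma}
\begin{proof}
At most $t$ SCCs contain the head of an updated edge. Any other SCC of $G$ contains no edge of $E^+$, and so is also an SCC of $G^-$. Write $G^-=G_0\setminus E^-$, where $|E^-|\le t$. It remains to count the SCCs $C$ of $G^-$ that are not in $\fam$.

Let $i$ be the least index such that $C$ is strongly connected in $H_i\setminus E^-$. All singletons belong to $\fam$, so $i\ge1$. Then $C$ is an SCC of $H_i\setminus E^-$ and, by the choice of $i$, it contains an edge of $E_i$. Let $W$ be the SCC of $H_i$ containing $C$, and let $d$ be the number of edges of $E^-$ in $H_i[W]$. We have $d\ge1$, since otherwise $C=W\in\fam$.

Fix $i$ and $W$, and suppose that $\ell$ SCCs of $H_i[W]\setminus E^-$ contain an edge of $E_i$. If $\ell\geq 2$, sort all SCCs of this graph topologically and cut the order just after the $\lfloor\ell/2\rfloor$-th of those $\ell$. Both sides have volume at least $\lfloor\ell/2\rfloor$, and every edge of $H_i$ from the later side to the earlier side is in $E^-$. Thus $d\ge\phi\lfloor\ell/2\rfloor$. In every case, $\ell\le2d/\phi+1\le3d/\phi$. For a fixed $i$, the values $d$ sum to at most $t$. Hence there are at most $3ht/\phi$ such SCCs $C$ in total.
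\end{proof}

\subsection{Entering the regular components}\label{s:enter}

Let $C\subseteq R(s)$ be an SCC of $G$ with $s\notin C$. An \emph{entry edge} of $C$ (for $s$) is an edge of $G$ from $R(s)\setminus C$ to $C$.

For $P\in\fam$, let $I_P$ be the set of vertices outside $P$ that have an edge into $P$ in $G_0$. We store $I_P$ as an array, with one such edge for each member. This takes $\Ot(n^2)$ time per phase. The edges entering a regular SCC $C$ are the same in $G$ as in $G_0$. So to get an entry edge of $C$, it suffices to find a vertex of the nonempty set $I_C\cap R(s)$.

We use the standard method of isolating a witness by sampling~\cite{AGMN92,Sei95}. A \emph{sampler} for $P$ consists of $\Theta(\log n)$ independent random subsets of $I_P$ at each sampling rate $2^{-j}$, $1\le j\le\lceil\log_2n\rceil+1$. It \emph{fails} on a set $R$ if $I_P\cap R\neq\emptyset$ but none of its subsets meets $R$ in exactly one vertex. If $|I_P\cap R|=m\ge1$, then some rate lies in $(1/(4m),1/(2m)]$, and a subset with that rate isolates a vertex with probability at least $1/8$. We can therefore make the failure probability at most $n^{-4}$ for every fixed $R$.

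A sampler is evaluated through $\Ot(1)$ tests. For each of its subsets and each bit position, split the subset into two tests according to that bit of the vertex label. The subset meets $R(s)$ in exactly one vertex if and only if exactly one test of every pair is positive for $s$. In that case the outcomes spell the label of the vertex.

At the start of a phase, we draw $\rho=\lceil n^{1/8}\rceil$ independent samplers for each $P\in\fam$. The next lemma covers all possible updates simultaneously, so the samplers need not be kept secret.

\begin{lemma}\label{l:fail}
With high probability, for every graph obtainable from $G_0$ by at most $t$ updates and every source $s$, fewer than $2t$ samplers fail on $R(s)$.
\end{lemma}
\begin{proof}
For large $n$ there are at most $n^2$ samplers. On a fixed set they fail independently, so at least $2t$ of them fail with probability at most $(n^2)^{2t}(n^{-4})^{2t}=n^{-4t}$. There are at most $n^{2t}$ graphs and $n$ sources. A union bound gives error probability at most $n^{1-2t}$.
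\end{proof}

We evaluate the tests in two ways. The tests of the first sampler of each $P$ are \emph{fast}. There are $\Ot(n)$ of them. For each, add to $G$ a new sink with edges from the vertices of that test. We run Theorem~\ref{t:reach}(1) on this graph, initializing it in $n^{9/4+o(1)}$ time per phase. One query from $s$ yields $R(s)$ and the outcomes of all fast tests.

The tests of the other samplers are \emph{slow}. So are the \emph{prefix tests} $I_P\cap\{1,\dots,i\Delta\}$, where $P\in\fam$, $\Delta=\lceil n^{2/3}\rceil$ and $1\le i\le\lceil n/\Delta\rceil$.

\begin{lemma}\label{l:slow}
With $n^{19/8+o(1)}$ time per phase and $\Ot(n^{43/24})$ additional time per update, any slow test can be evaluated for any source in $O(t)$ time.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the $n\times\Ot(n^{4/3})$ matrix whose columns are the indicator vectors of the slow tests. By Lemma~\ref{l:test}, it is enough to provide access to the entries of $B\Gamma$.

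We compute $B$ and $B\Gamma$ explicitly at the start of the phase. The sampler columns take $\Ot(\rho)$ square products, which cost $n^{1/8+9/4+o(1)}=n^{19/8+o(1)}$. For the prefix tests, split $V$ into intervals of length $\Delta$. For each interval, multiply the corresponding columns of $B$ by the indicator vectors of the sets $I_P$ restricted to that interval. Then take prefix sums. Since $\omega(1,2/3,1)\le49/24$, this costs $n^{1/3+49/24+o(1)}=n^{19/8+o(1)}$.

By~\eqref{e:sm}, an update adds $x\,(e_v^\top B\Gamma)$ to $B\Gamma$, where $x$ is known from the data structure for $B$. We keep these at most $t$ rank-one terms unevaluated. An entry of $B\Gamma$ then takes $O(t)$ time, and the row $e_v^\top B\Gamma$ needed by an update takes $\Ot(tn^{4/3})=\Ot(n^{43/24})$ time.
\end{proof}

\begin{lemma}\label{l:regular}
Given $s$, entry edges of all regular SCCs $C\subseteq R(s)$ with $s\notin C$ can be found in $n^{1+o(1)}$ worst-case time.
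\end{lemma}
\begin{proof}
Compute $R(s)$ and all fast tests. For each such $C$, try its samplers in order until one yields a vertex of $I_C\cap R(s)$. Every slow sampler that we evaluate is preceded by a distinct sampler that failed. By Lemmas~\ref{l:fail} and~\ref{l:slow}, the slow samplers cost $\Ot(t^2)=o(n)$ in total.

All $\rho$ samplers fail for at most $2t/\rho=O(n^{1/3})$ components. For each of these, a binary search over the prefix tests finds an interval of length at most $\Delta$ that meets $I_C\cap R(s)$. Both sets are stored as arrays, so we can scan this interval. This costs $\Ot(t)+O(\Delta)=O(n^{2/3})$ per component, and $O(n)$ in total.
\end{proof}

\subsection{Reporting the tree}

We first obtain a slower tree query.

\begin{lemma}\label{l:medium}
A reachability tree from any vertex $s$ can be found in $t\,n^{1+o(1)}$ time.
\end{lemma}
\begin{proof}
Let $L$ contain one vertex of each exceptional SCC. Take the union of the skeleton of $G$, the edges from Lemma~\ref{l:regular}, and the subgraph from Lemma~\ref{l:paths}. By Lemma~\ref{l:exceptional}, building and searching this union takes $t\,n^{1+o(1)}$ time.

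We claim that in the union, $s$ reaches every SCC $C\subseteq R(s)$. Because of the skeleton, it is enough to reach one vertex of $C$. This is immediate if $s\in C$, and follows from Lemma~\ref{l:paths} if $C$ is exceptional. Any other $C$ has an entry edge, whose tail lies in a topologically earlier SCC contained in $R(s)$. The claim follows by induction along the topological order.
\end{proof}

Finally, we move the work on the exceptional SCCs into the update procedure. After each update, and for each exceptional SCC $C$ of $G$, apply Lemma~\ref{l:medium} to the reversed graph, with a vertex of $C$ as the source. This gives an in-tree of $G$ spanning all the vertices that can reach $C$. For each such vertex $s\notin C$, record the edge by which its tree path enters $C$. This is an entry edge of $C$ for $s$, and one traversal of the tree finds all these edges. By Lemma~\ref{l:exceptional}, the cost per update is $t^2n^{1+o(1)}=n^{23/12+o(1)}$.

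To answer a query $s$, take the skeleton of $G$, the edges from Lemma~\ref{l:regular}, and the edges recorded for $s$. This graph has $O(n)$ edges and contains an entry edge of every SCC in $R(s)$ other than that of $s$. By the same induction as in Lemma~\ref{l:medium}, a search from $s$ in it returns a tree spanning $R(s)$. The query takes $n^{1+o(1)}$ worst-case time.

Every part of the data structure costs at most $n^{23/12+o(1)}$ amortized time per update or $n^{19/8+o(1)}$ time per phase. Since $19/8-11/24=23/12$, the amortized update time is $n^{23/12+o(1)}$.

It remains to account for adaptivity. The guarantees of Theorem~\ref{t:hier} and Lemma~\ref{l:fail} are obtained with fresh randomness once $G_0$ is fixed, and they cover all possible updates of the phase. The data structures of Theorem~\ref{t:kms} tolerate adaptive operations. The random field elements are used only to evaluate tests, so the argument of Section~\ref{s:prelim} applies to them. This proves Theorem~\ref{t:tree}.

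\end{document}
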